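\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\calA}{\mathcal{A}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cl}{cl}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{abstract}
We prove Borel forms of the matching theorems of Marks--Unger and Lyons--Nazarov. First, we show that Hall's condition, strengthened by any factor greater than one, yields Borel matchings in locally finite Borel graphs of finite asymptotic separation index. This proves a conjecture of Bernshteyn--Bowen--Weilacher. Second, we show that if finitely many translations of a compact Lie group have a spectral gap and generate a bipartite graph, then this graph has a Borel perfect matching. This applies to the acyclic graphs generated by independent rotations with algebraic entries. Both results come from a new method for rounding flows.
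\end{abstract}

\title{Borel matchings for expanding graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

By a \emph{graph} on $X$ we mean a symmetric irreflexive relation $G$ on $X$. We write $N_G(F)$ for the set of points with a neighbor in $F$, and call $G$ \emph{locally finite} if $N_G(F)$ is finite whenever $F$ is. A \emph{matching} is a set of pairwise disjoint edges. It \emph{covers} the endpoints of these edges, and is \emph{perfect} if it covers $X$. A \emph{bipartition} is a partition $(A,B)$ of $X$ such that all edges run between $A$ and $B$. We say that $G$ is \emph{bipartite} if it has a bipartition, definable or not.

Our subject is the existence of Borel matchings in Borel graphs on Polish spaces. Conley--Miller \cite{CM} found Borel perfect matchings in acyclic locally countable graphs of degree at least three, given a Borel choice of finitely many ends from each component. They also showed that the ends can be dispensed with, at the cost of a null set when the graph is hyperfinite, and at the cost of a meager set when it is locally finite. In general something must be assumed or discarded. Marks \cite{Marks} found acyclic regular Borel graphs of every degree at least two with no Borel perfect matching, and such graphs can be hyperfinite \cite{CJMST20}. In the examples of Laczkovich \cite{Lac} and Kun \cite{Kun}, discarding a null set does not help.

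Beyond the acyclic case, the two basic existence theorems concern bipartite graphs with expansion. Marks--Unger \cite{MU16} obtain a perfect matching off a meager set when finite sets expand, and Lyons--Nazarov \cite{LN} obtain one off a null set when measurable sets expand. We prove forms of both theorems in which nothing is discarded.

The \emph{$r$-components} of a set $U \subseteq X$ are the components of the graph on $U$ joining points at $G$-distance at most $r$. A locally finite Borel graph has \emph{finite asymptotic separation index} if there exists $s \in \N$ such that, for all $r \in \N$, its vertices can be partitioned into $s+1$ Borel sets with finite $r$-components. This notion is due to Conley--Jackson--Marks--Seward--Tucker-Drob \cite{CJMST23}. They showed that it holds for the graphs of free Borel actions of many groups, including all polycyclic ones, and that it holds for every locally finite Borel graph on a comeager invariant Borel set.

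\begin{introtheorem}\label{intro:Hall}
Suppose that $G$ is a locally finite Borel graph of finite asymptotic separation index, $(A,B)$ is a Borel bipartition of $G$, and there exists $c>1$ such that $|N_G(F)| \ge c|F|$ for all finite $F \subseteq A$. Then some Borel matching of $G$ covers $A$.
\end{introtheorem}

This was conjectured by Bernshteyn--Bowen--Weilacher \cite[Conjecture 1.12]{BBW}. They proved it when $c$ exceeds an absolute constant, when $c \ge 2$ and $s=1$, when the points of $B$ have degree at most two, and for unbalanced graphs of large degree. They also obtained the conclusion off a null set, and the weakening in which matched points need only be at bounded distance. Laczkovich's example rules out $c=1$, and those of Marks show that the hypothesis on the index cannot be dropped.

There is a two-sided version, requiring no Borel bipartition.

\begin{introtheorem}\label{intro:perfect}
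Suppose that $G$ is a bipartite locally finite Borel graph of finite asymptotic separation index, and there exists $c>1$ such that $|N_G(F)| \ge c|F|$ for all finite sets $F$ of vertices. Then $G$ has a Borel perfect matching.
\end{introtheorem}

Passing to a comeager set, one recovers the Marks--Unger theorem \cite[Theorem 1.3]{MU16}.

A \emph{flow} on $G$ is a function $f \colon G \to \R$ with $f(x,y) = -f(y,x)$, and its \emph{divergence} is given by $\dv f(x) = \sum_y f(x,y)$. The source of both theorems is a Borel integral flow theorem.

\begin{introtheorem}\label{intro:flow}
Suppose that $G$ is a Borel graph of bounded degree and finite asymptotic separation index on a Polish space $X$, $d \colon X \to \Z$ is Borel, $\epsilon>0$, and $f$ is a Borel flow with $\dv f \ge d+\epsilon$. Then there is an integer-valued Borel flow $g$ with $|g-f|<1$ and $\dv g \ge d$.
\end{introtheorem}

Our method also reaches graphs which are not hyperfinite. Suppose that $X$ is a compact group with Haar probability measure $\mu$, and that $S \subseteq X \setminus \{1\}$ is finite and symmetric. Let $G_S$ be the graph on $X$ joining $x$ to $sx$, for $s \in S$. We say that $S$ is \emph{expanding} if there exists $c>1$ such that $\mu(SY) \ge c\mu(Y)$ whenever $\mu(Y) \le 1/2$. This is the case when averaging over $S$ has a spectral gap.

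\begin{introtheorem}\label{intro:Lie}
Suppose that $X$ is a compact Lie group, $S \subseteq X \setminus \{1\}$ is finite, symmetric, and expanding, and $G_S$ is bipartite. Then $G_S$ has a Borel perfect matching.
\end{introtheorem}

Off a null set, this is the Lyons--Nazarov theorem. By results of Bourgain--Gamburd \cite{BG} and Benoist--de Saxc\'e \cite{BdS}, the hypotheses hold whenever $S$ consists of free generators, and their inverses, for a dense subgroup with algebraic entries of a connected compact simple Lie group. An example in $\mathrm{SO}(3)$ is given by the rotations through $\pm\arccos(3/5)$ about two perpendicular axes. These graphs are acyclic, but they are not hyperfinite on any conull set, so neither a choice of ends nor Theorem \ref{intro:perfect} is available for them. Null sets are also the issue in the Borel Ruziewicz problem, which was recently solved by Slutsky \cite{Slutsky}. That result concerns finitely additive measures, and we do not use it.

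To round a flow, we repeatedly halve its denominator along walks of odd edges. This goes back at least to Gabow \cite{Gabow}, and dyadic rounding of Borel flows appears in \cite{MU17}. The difficulty is that the walks can be infinite. The new point is to maintain a partition into trees of bounded size, each holding a spare unit of flow that can be moved to any of its vertices. A suitable placement of these units makes every walk short, and short walks allow us to rebuild the trees after halving.

The proof of Theorem \ref{intro:Lie} draws on several further ideas: Beck's shattering argument \cite{Beck}, the ball carving of Linial--Saks \cite{LS}, the reuse of random variables on the pieces of a finite partition as in \cite{CGMPT}, and the closure operation behind the online matchings of Feldman--Friedman--Pippenger \cite{FFP}.

In \S\ref{trails}, we isolate the finite combinatorics of placing the spare units. In \S\ref{flows}, we use it to round flows. In \S\ref{Borel}, we prove Theorems \ref{intro:Hall}, \ref{intro:perfect}, and \ref{intro:flow}. In \S\ref{polyhedral}, we find a substitute for the asymptotic separation index in Euclidean space, and in \S\ref{Lie}, we prove Theorem \ref{intro:Lie}.

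\section{Short trails}\label{trails}

We use the local lemma in the following form.

\begin{theorem}[Erd\H{o}s--Lov\'asz]\label{LLL}
Suppose that $\mathcal{B}$ is a finite family of events in a finite product of probability spaces, each determined by a specified non-empty set of coordinates. Suppose also that for all $B \in \mathcal{B}$, the probabilities of the events sharing a coordinate with $B$, including $B$ itself, sum to at most $1/4$. Then some outcome avoids all of the events.
\end{theorem}

\begin{proof}
Apply \cite[Lemma 5.1.1]{AS} with the weights $2\Pr(B)$.
\end{proof}

A \emph{pairing} on a set is a fixed-point free involution of one of its subsets. For $\Delta \ge 2$, a \emph{network of degree $\Delta$} consists of:
\begin{enumerate}
\item A set of \emph{switches} $v$, with pairwise disjoint sets $P_v$ of at most $\Delta$ \emph{ports}. We regard the ports of each switch as numbered.
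\item A pairing $w$ on the set of all ports, whose pairs are the \emph{wires}.
\item Pairings $\pi_{v,0},\dots,\pi_{v,\Delta-1}$ on each $P_v$, such that every port of $v$ is left unpaired by at least one of them.
\end{enumerate}
Distances and components in a network refer to the graph in which two switches are adjacent if a wire joins them.

A \emph{setting} is a function $\sigma$ from the switches to $\{0,\dots,\Delta-1\}$. Given a partial setting $\sigma$, a \emph{$\sigma$-trail of length $n$} is an injective sequence $(p_1,q_1,\dots,p_n,q_n)$ of ports such that $p_{j+1} = w(q_j)$ for $j<n$, and $q_j = \pi_{v_j,\sigma(v_j)}(p_j)$ for $j \le n$, where $v_j$ is in the domain of $\sigma$. We say that the trail \emph{passes through} the switches $v_j$, and that it \emph{links} $w(p_1)$ and $w(q_n)$, when these are defined. A wire counts as a trail of length zero linking its two ports. Trails can be reversed, and a $\sigma$-trail of given length is determined by any one of its ports and the position of that port. We say that $\sigma$ is \emph{$\ell$-short} if there are no $\sigma$-trails of length $\ell$.

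\begin{proposition}\label{finite}
For all $\Delta \ge 2$, there exists $\ell = \ell(\Delta)$ such that every finite network of degree $\Delta$ has an $\ell$-short setting.
\end{proposition}

\begin{proof}
Choose the values of $\sigma$ independently and uniformly. Follow the trail beginning at a given port, revealing $\sigma(v)$ only upon first arriving at $v$. Each time that a value is revealed, the port of arrival is unpaired with conditional probability at least $1/\Delta$. A trail of length $n$ passes through at least $2n/\Delta$ distinct switches, so the probability that one begins at the given port is at most $\alpha^n$, where
\[
\alpha = (1-1/\Delta)^{2/\Delta}<1.
\]

For each sequence $T$ which is a trail of length $\ell$ for some setting, let $B_T$ be the event that $T$ is a $\sigma$-trail. It is determined by the values of $\sigma$ at the switches through which $T$ passes, of which there are at most $\ell$. Given a switch $v$, the sum of $\Pr(B_T)$ over all $T$ passing through $v$ is the expected number of $\sigma$-trails of length $\ell$ passing through $v$. There are never more than $2\ell\Delta$ such trails, and there are none unless a trail of length at least $\ell/2$ begins at a port of $v$. So this sum is at most $2\ell\Delta^2\alpha^{\ell/2}$, and Theorem \ref{LLL} applies once $2\ell^2\Delta^2\alpha^{\ell/2} \le 1/4$.
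\end{proof}

The events above can have far too many neighbors for the Borel local lemma of \cite{BW} to apply. Instead, we use the fact that setting some of the switches leaves a problem of the same kind and of the same degree. Suppose that $\sigma$ is a partial setting and $U$ is a set of switches disjoint from its domain. The network \emph{induced on $U$ by $\sigma$} consists of the switches of $U$, with their ports and pairings, and has a wire between two of these ports whenever a $\sigma$-trail links them.

\begin{proposition}\label{compose}
Suppose that $\sigma$ is an $m$-short partial setting, and $\sigma'$ is an $n$-short setting of the network induced on $U$ by $\sigma$. Then $\sigma \cup \sigma'$ is $mn$-short.
\end{proposition}

\begin{proof}
The passages of a $(\sigma \cup \sigma')$-trail through $U$ form a $\sigma'$-trail, so there are at most $n-1$ of them. They separate at most $n$ $\sigma$-trails, so the total length is at most $(n-1)+n(m-1)<mn$.
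\end{proof}

\begin{proposition}\label{stages}
Suppose that the switches of a network of degree $\Delta$ are linearly ordered, and partitioned into sets $U_0,\dots,U_s$ with finite $\ell^s$-components, where $\ell = \ell(\Delta)$. Then the network has an $\ell^{s+1}$-short setting.
\end{proposition}

\begin{proof}
The empty setting is $1$-short. Suppose that $i \le s$ and we have an $\ell^i$-short partial setting with domain $\bigcup_{j<i}U_j$. The wires of the network it induces on $U_i$ join switches at distance at most $\ell^i$, so this network has finite components. On each of them, take the lexicographically least $\ell$-short setting. By Proposition \ref{compose}, the resulting extension is $\ell^{i+1}$-short.
\end{proof}

We refer to the setting produced by this proof as \emph{canonical}.

\section{Integral flows}\label{flows}

Throughout this section, $H$ is a graph of degree at most $\Delta$ on a linearly ordered set $V$, where $\Delta \ge 2$. As we will need two different notions of definability, we first describe what they have in common.

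A \emph{labeling} is a function on $V$ with finite range. An algebra $\calA$ of subsets of $V$ is \emph{local} if, for every $r \in \N$ and every $\calA$-measurable labeling, the isomorphism type of the ordered labeled ball of radius $r$ rooted at $v$ is an $\calA$-measurable function of $v$. A network is \emph{over $H$} if its switches are points of $V$, and there is a bound on the $H$-distance between switches joined by a wire.

The order allows each point to number the points near it. So networks over $H$, subgraphs of $H$, and functions on $H$ with finite range are all coded by labelings, and we call them $\calA$-measurable when these labelings are. If $\calA$ is local, then measurability is preserved by every construction that looks only a bounded distance and uses the order to make its choices. We say that $\calA$ \emph{has short trails} if every $\calA$-measurable network over $H$ has an $\calA$-measurable $m$-short setting, for some $m$.

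Fix \emph{capacities} $\kappa \colon H \to \Z$ and \emph{demands} $d \colon V \to \Z$, both with finite range. A \emph{$k$-solution} is an integer-valued flow $g$ on $H$ such that $g \le k\kappa$ and $\dv g \ge kd$. Its \emph{excess} at $v$ is $\dv g(v)-kd(v)$. A directed edge $(v,v')$ is \emph{unsaturated} if $g(v,v')<k\kappa(v,v')$, and a directed path is unsaturated if all of its edges are. We say that $g$ is \emph{flexible} if there exists $L$ such that from every point there is an unsaturated path, of length at most $L$, to a point of positive excess.

To \emph{push} along a directed walk is to increase $g$ by one on each of its edges, and decrease $g$ by one on their reversals. This moves a unit of excess from the end of the walk to its start, and leaves the reversed walk unsaturated.

Suppose that $g$ is flexible. Let each point of excess zero select the first edge of a shortest unsaturated path to a point of positive excess. The selected edges form a spanning forest, whose trees we call the \emph{cells} of $g$. They have bounded size, and each contains exactly one point of positive excess, its \emph{root}. Edges of $H$ outside of this forest are \emph{outer}.

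To \emph{reroot} a cell $T$ at $h \in T$ is to push along the path in $T$ from $h$ to the root. The result is again a $k$-solution. It has positive excess at $h$, and every edge of $T$ is unsaturated when directed towards $h$. As only the flow on the edges of $T$ and the excess at the points of $T$ are affected, different cells can be rerooted independently.

\begin{proposition}\label{halving}
Suppose that $\calA$ is a local algebra with short trails, $\kappa$ and $d$ are $\calA$-measurable, and there is an $\calA$-measurable flexible $k$-solution, where $k$ is a power of two. Then there is an $\calA$-measurable flexible $1$-solution.
\end{proposition}

\begin{proof}
It is enough to turn a measurable flexible $2k$-solution $g$ into a measurable flexible $k$-solution. Let $M$ bound the size of the cells of $g$. Call an edge \emph{odd} if the flow on it is odd. In every $2k$-solution, the number of odd edges at a point has the same parity as the excess there.

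We define a network over $H$ whose switches are the roots. The ports of the root of $T$ are the pairs $(v,e)$ for which $v \in T$ and $e$ is an odd outer edge at $v$. Two ports are joined by a wire if they involve the same edge. Note that rerooting does not change the flow on outer edges.

To each port $(h,e)$ of $T$ we associate a \emph{state} of $T$. First reroot $T$ at $h$. Then fix a pairing of the odd edges at each $v \in T$, in such a way that $e$ is unpaired at $h$, and the number of unpaired odd edges at each $v$ is at most the excess at $v$. This is possible: if $v \ne h$, then we need leave an edge unpaired only when the excess is odd, whereas at $h$ we leave one edge unpaired if the excess is odd, and two if it is even, and therefore at least two. If $T$ has no ports, then we give it a single state, by letting $h$ be its root and pairing as many odd edges as possible at every point.

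Each state of $T$ gives a pairing of its ports: two ports are paired if their edges are the first and last edges of a walk, entering and leaving $T$ at these ports, whose consecutive edges are paired and whose other edges belong to $T$. The state associated with a port leaves that port unpaired. After repeating states as necessary, we therefore have a measurable network of degree $\Delta M$. Fix a measurable $m$-short setting, and put every cell in the corresponding state.

The pairings at the points now partition the odd edges into maximal walks without repeated edges. A walk with $m+1$ outer edges would give a trail of length $m$. So every walk is finite, of length at most $M' = (m+1)M$, and is either closed or \emph{open}, with an unpaired edge at each end. Choose a direction for each walk, push along it, and let $g'$ be the resulting flow. All of its values are even, and $g' \le 2k\kappa$, since we have only changed odd values by one. At each point, the number of open walks starting there plus the number ending there is at most the excess before the pushes. Hence $g'$ is a $2k$-solution, and its excess is positive at the start of every open walk.

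To see that $g'$ is flexible, note that all of the reversed walks are unsaturated. So from any point of an open walk we can reach positive excess in at most $M'$ steps, and from any point of a closed walk we can reach any other in at most $M'$ steps. Given $v \in V$, follow the path in its cell from $v$ to the point $h$ given by the state of the cell. The edges which were even are still unsaturated. An edge on a closed walk can be bypassed, and if we meet an open walk, then we are done. If we arrive at $h$ without meeting an open walk, then the excess at $h$ was not changed by the pushes, so it is positive. This takes at most $MM'$ steps, thus $g'/2$ is a measurable flexible $k$-solution.
\end{proof}

\section{Borel matchings}\label{Borel}

We fix a Borel linear order on each Polish space that we consider. The Lusin--Novikov theorem \cite[Theorem 18.10]{Kechris} ensures that the algebra of Borel sets is local for every Borel graph of bounded degree, and we use it without comment in similar situations.

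\begin{proposition}\label{Borel:short}
Suppose that $G$ is a locally finite Borel graph of finite asymptotic separation index on a Polish space $X$. Then every Borel network whose switches lie in $X$, and whose wires join switches at bounded $G$-distance, has a Borel $m$-short setting for some $m$.
\end{proposition}

\begin{proof}
Let $s$ witness that the index is finite, let $b$ bound the distances in question, and let $\ell$ be given by Proposition \ref{finite}. A Borel partition of $X$ into $s+1$ sets with finite $b\ell^s$-components gives a partition as in Proposition \ref{stages}, and the canonical setting is Borel.
\end{proof}

\begin{proposition}\label{Borel:flexible}
Suppose that $G$, $d$, $\epsilon$, and $f$ are as in Theorem \ref{intro:flow}, $d$ is bounded, and $|f|<1$. Then there is a Borel flexible $1$-solution for the capacities $\lceil f \rceil$ and the demands $d$.
\end{proposition}

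\begin{proof}
Let $\Delta$ bound the degree of $G$, and fix a power of two $k>\Delta/\epsilon$. Rounding the values of $kf$ towards zero gives a Borel $k$-solution whose excess is everywhere at least $k\epsilon-\Delta>0$. It is trivially flexible, so we can appeal to Propositions \ref{halving} and \ref{Borel:short}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:flow}]
By subtracting an integer-valued Borel flow from $f$, and its divergence from $d$, we can assume that $|f|<1$. We can also assume that $\epsilon \le 1$, and replace $d$ with $\max(d,-\Delta-1)$, where $\Delta$ bounds the degree. Then Proposition \ref{Borel:flexible} applies, and every $1$-solution $g$ satisfies $\lfloor f \rfloor \le g \le \lceil f \rceil$.
\end{proof}

Given a bipartition $(A,B)$, the \emph{matching constraints} are the capacities which are $1$ from $A$ to $B$ and $0$ from $B$ to $A$, together with the demands which are $1$ on $A$ and $-1$ on $B$. A $1$-solution for them is just a set of edges meeting every point of $A$ at least once, and every point of $B$ at most once. The first paragraph of the next proof is a version of the reduction to unbalanced graphs in \cite[Theorem 1.13]{BBW}.

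\begin{proposition}\label{Borel:fractional}
Suppose that $G$ and $(A,B)$ are as in Theorem \ref{intro:Hall}. Then there is a spanning Borel subgraph $H \subseteq G$ of bounded degree on which the matching constraints have a Borel flexible $1$-solution.
\end{proposition}

\begin{proof}
Let $s$ witness that the index is finite. Fix positive integers $p>q$ with $p/q \le c$, and $r>s+1$ so large that
\[
q \cdot \frac{r+s+1}{r-s-1} \le p-\frac12.
\]
Fix a Borel partition $U_0,\dots,U_s$ into sets with finite $2r$-components. Put $\omega_i(v) = \max(0,r-\mathrm{dist}_G(v,U_i))$ and $\omega = \sum_i \omega_i$, so that $\omega \ge r$. On the set $A_i = \{x \in A \mid \omega_i(x)>0\}$, the relation of having a common neighbor has finite components, since each lies within distance $r$ of a single $2r$-component of $U_i$. Apply Hall's theorem to each component, with $p$ copies of every point of $A$ and $q$ copies of every point of $B$. This yields a Borel $\N$-valued function $f_i$ on the edges, supported on those meeting $A_i$, whose sum is $p$ at each point of $A_i$ and at most $q$ at each point of $B$. For adjacent $x \in A$ and $y \in B$, set
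\[
f(x,y) = -f(y,x) = \frac{1}{p-1/4}\sum_{i \le s}\frac{\omega_i(x)}{\omega(x)}f_i(x,y).
\]
As $\omega_i(x)/\omega(x) \le (\omega_i(y)+1)/(\omega(y)-s-1)$, the flow into each point of $B$ is at most $(p-1/2)/(p-1/4)$. The flow out of each point of $A$ is $p/(p-1/4)$.

The support $H$ of $f$ has degree at most $(s+1)p$, and has finite asymptotic separation index, being a subgraph of $G$. So Proposition \ref{Borel:flexible} applies, with $\epsilon = 1/(4p)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:Hall}]
In the solution given by Proposition \ref{Borel:fractional}, keep only the least edge at each point of $A$.
\end{proof}

To do without a Borel bipartition, we pass to the \emph{double} of $G$. Its vertices are $x^+$ and $x^-$, for $x \in X$, and it joins $x^+$ to $y^-$ whenever $x \mathrel{G} y$. The points $x^+$ play the role of $A$. Given a $1$-solution $g$ of the matching constraints on a subgraph of the double, we call $y$ a \emph{child} of $x$, and $x$ a \emph{parent} of $y$, if $g(x^+,y^-)=1$. A \emph{line} is an injective sequence $(x_i)_{i \in \Z}$ in which $x_{i+1}$ is the only child of $x_i$, for all $i$.

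\begin{proposition}\label{Borel:children}
Suppose that $G$ is a bipartite locally finite Borel graph, and that each point is assigned a non-empty set of its neighbors as children, in a Borel fashion, so that no point has two parents and there are no lines. Then $G$ has a Borel perfect matching.
\end{proposition}

\begin{proof}
We treat separately three kinds of components of the parent relation. A component with a parentless point is a rooted tree in which every point has a child. Proceeding from the root one generation at a time, match each point which is not yet matched with its least child. If a component contains a directed cycle, then this cycle is unique, and has even length since $G$ is bipartite. Match alternate edges of the cycle, starting from its least point, and treat the rooted trees that remain as before.

On the union of the other components, the parent function is an aperiodic finite-to-one Borel surjection. As there are no lines, it is not injective on any component. By \cite[Proposition 2.8]{CM}, the graph generated by a countable-to-one Borel surjection has a Borel perfect matching on the union of the components on which the function is not injective.
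\end{proof}

Lines can be eliminated with one more network. Suppose that $H$ is a subgraph of the double of bounded degree, with vertex set $V$, and $g$ is a flexible $1$-solution of the matching constraints on $H$. The switches of the \emph{line network} of $g$ are the roots of its cells. For each point $v$ of a cell $T$, the root of $T$ has a port $p_v$, as well as a port $(v,e)$ for each outer edge $e$ at $v$ that carries flow. Wires join the two ports involving the same edge, and join $p_{x^+}$ to $p_{x^-}$ whenever $x^+,x^- \in V$.

The cell $T$ has a state for each $h \in T$, in which it is rerooted at $h$. In this state, each $v \in T$ of excess zero lies on exactly one edge $e$ carrying flow. If $e$ is outer, then we pair $p_v$ with $(v,e)$. If $e$ is an edge of $T$ whose other endpoint $v'$ also has excess zero, then we pair $p_v$ with $p_{v'}$. All ports at $h$ are unpaired, so after repeating states we do have a network. Each setting $\sigma$ reroots the cells, giving a $1$-solution $g_\sigma$.

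\begin{proposition}\label{Borel:lines}
Suppose that $(x_j)_{j \in \Z}$ is a line of $g_\sigma$, $i \in \Z$, and $n \ge 1$. Then there is a $\sigma$-trail of length at least $n$ which passes only through roots of the cells containing $x_j^+$ and $x_{j+1}^-$, for $i \le j<i+n$.
\end{proposition}

\begin{proof}
Every $x_j$ has exactly one child and one parent, so $x_j^+$ and $x_j^-$ have excess zero. There is therefore a trail from $p_{x_j^+}$ to $p_{x_{j+1}^-}$, of length two if the edge joining these points is outer, and of length one otherwise. Consecutive trails of this form are joined by wires.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:perfect}]
Let $G'$ be the double of $G$, together with the edges joining $x^+$ to $x^-$. The projection from $G'$ to $G$ is two-to-one and does not increase distances, so $G'$ has finite asymptotic separation index. The double therefore satisfies the hypotheses of Theorem \ref{intro:Hall}, so Proposition \ref{Borel:fractional} yields a Borel flexible $1$-solution $g$. The wires of its line network join switches at bounded $G'$-distance. By Proposition \ref{Borel:short}, this network has a Borel setting $\sigma$ whose trails have bounded length. Then $g_\sigma$ has no lines by Proposition \ref{Borel:lines}, so Proposition \ref{Borel:children} applies.
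\end{proof}

\section{Polyhedral settings}\label{polyhedral}

We next show that a random setting leaves very little to repair. Given $n \in \N$ and a setting $\sigma$, call a switch \emph{bad} if a $\sigma$-trail of length $n$ links one of its ports to some port. The first switch along any trail of length $n+2$ is bad, so the restriction of $\sigma$ to the other switches is $(n+2)$-short. The \emph{residual network} is the network induced on the bad switches by this restriction.

\begin{proposition}\label{shatter}
For all $\Delta \ge 2$, there exist $n$ and $C$ with the following property. Suppose that $v$ is a switch of a network of degree $\Delta$, the values of $\sigma$ are chosen independently and uniformly, and $k \ge 1$. Then the probability that $v$ lies in a component of the residual network with at least $Ck$ switches is at most $2^{-k}$.
\end{proposition}

\begin{proof}
Let $\alpha$ be as in the proof of Proposition \ref{finite}. Fix $n$ so large that $(4b)^4\alpha^n \le 1/2$, where $b = \Delta(n+2)$, and set $C = 2b^2$.

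A \emph{move} consists of a port number and a length $j \le n+1$. To execute it from a switch is to follow the $\sigma$-trail of length $j$ which links that port to another, arriving at the switch of the latter. The move fails if there is no such trail. Let $J$ be the graph joining switches which are one move apart. It has degree at most $b$, so its balls of radius two have at most $C$ elements. Switches which are adjacent in the residual network are adjacent in $J$.

Suppose that the component of $v$ has at least $Ck$ switches. Starting with $v_0=v$, we can then find bad switches $v_0,\dots,v_{k-1}$, each after the first being at $J$-distance exactly three from the set of its predecessors. The trail witnessing that $v_i$ is bad stays within $J$-distance one of $v_i$. So these $k$ trails have no switches in common, and together pass through at least $2kn/\Delta$ switches. Hence there is a rooted plane tree with $3(k-1)+k$ edges, labeled by moves, which can be executed from $v$ without failure, and whose execution passes through at least $2kn/\Delta$ distinct switches.

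There are at most $(4b)^{4k}$ labeled trees of this size. Execute a fixed one, revealing the value of $\sigma$ at a switch only upon the first attempt to pass through it. Each such attempt fails with conditional probability at least $1/\Delta$, so the tree has the above property with probability at most $\alpha^{kn}$. And $(4b)^{4k}\alpha^{kn} \le 2^{-k}$.
\end{proof}

For the rest of this section, $Y$ is a compact subset of $\R^D$, and $\Gamma$ is a group of linear isometries which preserves $Y$ and acts freely on it. We order $Y$ lexicographically. A subset of $Y$ is \emph{polyhedral} if it is the trace of a finite Boolean combination of closed half-spaces, and a function is polyhedral if it has finite range and polyhedral fibers. A network is polyhedral if its switches lie in $Y$, and there are a finite set $F \subseteq \Gamma$ and a polyhedral labeling of $Y$ whose value at $y$ specifies whether $y$ is a switch, its ports and pairings, and, for each port on a wire, an element $\gamma \in F$ and the port of $\gamma y$ at the other end.

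If $E \subseteq \Gamma$ is finite, then any function of $y$ determined by the order of the points $\gamma y$, for $\gamma \in E$, and by polyhedral labels at these points, is polyhedral. So constructions which look a bounded distance preserve polyhedrality. By compactness and freeness, every sufficiently fine grid of half-open cubes \emph{separates $E$}, in the sense that for all $y \in Y$, the points $\gamma y$, for $\gamma \in E$, lie in distinct cubes.

It will be crucial that the following bound depends only on the degree.

\begin{proposition}\label{poly:short}
For all $\Delta \ge 2$, there exists $\lambda = \lambda(\Delta)$ such that every polyhedral network of degree $\Delta$ has a polyhedral $\lambda$-short setting.
\end{proposition}

\begin{proof}
Take $\ell$ from Proposition \ref{finite}, take $n$ and $C$ from Proposition \ref{shatter}, and set $\lambda = (n+2)\ell^3$. Fix a polyhedral network of degree $\Delta$. We can assume that the corresponding set $F$ contains the identity.

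\begin{lemma}\label{poly:growth}
For all sufficiently large $R$, there is a polyhedral setting in whose residual network all balls of radius $R$ have at most $R^2$ switches.
\end{lemma}

\begin{proof}
Set $E = F^{(n+2)(R+1)}$, so that $|E| = e^{O(R)}$. Here and below, implicit constants depend only on $D$ and the network. Fix a grid separating $E$. Give its finitely many cubes meeting $Y$ independent uniform values below $\Delta$, and let $\sigma(y)$ be the value of the cube containing $y$. Let $B_y$ be the event that $y$ is bad and its ball of radius $R$ in the residual network has more than $R^2$ switches. This depends only on the values of $\sigma$ on $Ey$. As these are independent, $\Pr(B_y) \le 2^{-\lfloor R^2/C \rfloor}$.

The event $B_y$ is determined by the \emph{pattern} of $y$, which records the cube and the label of $\gamma y$, for each $\gamma \in E$. So there are only finitely many distinct events. Fix a cube $Q$ and $\gamma_0 \in E$. As $y$ ranges over $\gamma_0^{-1}Q$, each $\gamma y$ ranges over an isometric copy of $Q$, which meets $O(1)$ hyperplanes of the grid. The pattern of such a point $y$ is therefore determined by the signs of $O(|E|)$ affine functions. Since $N$ affine functions on $\R^D$ have $O(N^D)$ sign patterns, at most $O(|E|^{D+1})$ patterns involve $Q$. So each event shares a cube with $e^{O(R)}$ events, and Theorem \ref{LLL} applies when $R$ is large.
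\end{proof}

\begin{lemma}\label{poly:carve}
If $R$ is sufficiently large, then the switches of the residual network given by Lemma \ref{poly:growth} can be partitioned into three polyhedral sets whose $\ell^2$-components in that network have at most $R^2$ elements.
\end{lemma}

\begin{proof}
Write $B(v,j)$ for the closed balls of the residual network. Put $r = \ell^2$, $\theta = R^{-3/4}$, and $\rho = \lfloor R/6 \rfloor$, and suppose that $R$ is so large that $(1+\theta)^{\lfloor \rho/r \rfloor}>R^2$. A fine grid gives a polyhedral coloring of the switches in which distinct switches of the same color are at distance greater than $R$.

Given a polyhedral set $W$ of switches, declare its elements \emph{active}, and run through the colors in order. Each active $v$ of the current color finds the least multiple $j \ge 0$ of $r$ for which $B(v,j+r) \setminus B(v,j)$ has at most $\theta$ times as many active switches as $B(v,j)$. The choice of $R$ ensures that $j+r \le \rho$. The active switches of $B(v,j)$ become a \emph{cluster}, the other active switches of $B(v,j+r)$ are \emph{postponed}, and all of these cease to be active.

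This partitions $W$ into two polyhedral sets: a union of clusters, any two of which are at distance greater than $r$, and the set $W'$ of postponed switches. Charging postponed switches to their clusters, we see that
\[
|W' \cap B(v,j)| \le \theta\,|W \cap B(v,j+2\rho)|
\]
for all $v$ and $j$. Start with the set of all switches, and perform this procedure three times, each time on the switches just postponed. As $\theta^3|B(v,6\rho)| \le R^{-1/4}<1$, no switch $v$ is postponed three times. So the three unions of clusters are as desired.
\end{proof}

Proposition \ref{stages} now gives an $\ell^3$-short setting of the residual network. The canonical one is polyhedral, since the components involved have bounded size. By Proposition \ref{compose}, using it on the bad switches, and the original setting on the others, yields a $\lambda$-short setting.
\end{proof}

\begin{proposition}\label{poly:layers}
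Suppose that $q \in \N$, and that the switches of a network of degree $\Delta$ are partitioned into polyhedral \emph{layers} $L_0,L_1,\ldots$, such that the restriction of the network to each finite union of layers is polyhedral. Then there is a setting, polyhedral on every layer, in which every trail meeting at most $q$ layers has length less than $\lambda^q$, where $\lambda = \lambda(\Delta)$.
\end{proposition}

\begin{proof}
We set the layers in increasing order. At stage $j$, take the network induced on $L_j$ by the setting of the earlier layers, and delete the wires coming from trails of length at least $\lambda^q$. The result is polyhedral, so it has a polyhedral $\lambda$-short setting.

We check, by induction on $i \le q$, that a trail meeting at most $i$ layers has length less than $\lambda^i$. This is clear when $i=0$. Otherwise, let $L_j$ be the highest layer met by the trail. Its segments outside of $L_j$ have length less than $\lambda^{i-1}$, so the corresponding wires were not deleted at stage $j$. The trail therefore passes through $L_j$ at most $\lambda-1$ times, and we conclude as in Proposition \ref{compose}.
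\end{proof}

\section{Matchings in compact groups}\label{Lie}

Throughout this section, $X$ and $S$ are as in Theorem \ref{intro:Lie}. We realize $X$ as a group of orthogonal matrices, and thus as a compact subset of some $\R^D$ on which left and right translations act by linear isometries. We write $B(x,\delta)$ for the open balls of $X$.

The first step is to find a fractional solution near a given null set, in which flow only passes between points of nearly the same height.

\begin{proposition}\label{height}
Suppose that $N \subseteq X$ is null. Then there exist $m \ge 1$, a power of two $k$, and functions $t \colon X \to \N \cup \{\infty\}$ and $g_s \colon X \to \N$, for $s \in S$, such that the following hold, where $u(y) = \min_{s \in S}t(sy)$:
\begin{enumerate}
\item The function $t$ is finite on $N$.
\item For all $n \in \N$, the set $t^{-1}(n)$ is polyhedral, as is the restriction of each $g_s$ to it.
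\item If $t(x)<\infty$, then $\sum_s g_s(x)>k$.
\item For all $y \in X$, we have $\sum_s g_s(s^{-1}y)<k$.
\item If $g_s(x)>0$, then $t(x)<\infty$ and $t(x)-m \le u(sx) \le t(x)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $c$ witness that $S$ is expanding, fix $1<a<c$, and put $\eta = (c-a)/8$. For measurable $Z \subseteq X$, set
\[
\Phi(Z) = \mu(SZ)-a\mu(Z).
\]
This function is continuous in measure, invariant under right translations, and satisfies $\Phi(Z \cup Z')+\Phi(Z \cap Z') \le \Phi(Z)+\Phi(Z')$. Call a measurable set $W$ \emph{small} if $\mu(W) \le \min(1/2,\eta/|S|)$, and call $Z$ \emph{admissible} for $W$ if $W \subseteq Z$ and $\mu(Z) \le 1/2$. Here, and in the next lemma, sets are taken modulo null sets.

\begin{lemma}\label{closure}
If $W$ is small, then there is a largest set $\cl(W)$ minimizing $\Phi$ among the sets admissible for $W$. The operation $\cl$ is monotone, and commutes with right translations.
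\end{lemma}

\begin{proof}
Let $\beta$ be the infimum in question, so that $\beta \le \Phi(W) \le \eta$. Every admissible $Z$ satisfies $\Phi(Z) \ge (c-a)\mu(Z)$. So $\beta \ge 0$, and admissible sets with $\Phi(Z) \le \beta+\eta$ have measure at most $1/4$. Fix admissible sets $Y_j$ with $\Phi(Y_j) \le \beta+2^{-j}\eta$, for $j \ge 1$. By induction on $j$, the set $Y_i \cup \dots \cup Y_j$ is admissible, and its value under $\Phi$ is at most $\beta+(2^{-i}+\dots+2^{-j})\eta$. By continuity, $\limsup_j Y_j$ is a minimizer. The same argument shows that minimizers are closed under countable unions, so there is a largest one.

Suppose that $W \subseteq W'$ are small, and put $Z = \cl(W)$ and $Z' = \cl(W')$. Then $Z \cap Z'$ is admissible for $W$, so $\Phi(Z \cup Z') \le \Phi(Z')$. As $Z \cup Z'$ is admissible for $W'$, it follows that $Z \subseteq Z'$. The last claim follows from the invariance of $\Phi$.
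\end{proof}

Fix a small open set $O \supseteq N$. For $n \in \N$, let $W_n$ be the set of points at distance at least $2^{-n}$ from $X \setminus O$, and put $Z_n = \cl(W_n)$. If $v \in B(1,2^{-n-1})$, then $W_nv \subseteq W_{n+1}$, so $Z_nv \setminus Z_{n+1}$ is null. By Fubini's theorem, almost every pair in $Z_n \times (X \setminus Z_{n+1})$ is at distance at least $2^{-n-1}$. The restrictions of $\mu$ to $Z_n$ and to $X \setminus Z_{n+1}$ therefore have disjoint compact supports. Using a fine grid, we obtain a polyhedral set $X_n$ containing a neighborhood of the first support and missing a neighborhood of the second. Put $X_n = Z_n = \emptyset$ for $n<0$. For each $n \in \Z$, it follows that for all sufficiently small $\delta>0$ and all $x \in X$:
\begin{enumerate}
\item[(a)] If $x \in X_n$, then $B(x,\delta) \setminus Z_{n+1}$ is null.
\item[(b)] If $x \notin X_n$, then $B(x,\delta) \cap Z_n$ is null.
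\end{enumerate}
In particular, the sets $X_n$ are increasing, and their union contains $O$. Let $t(x)$ be the least $n$ with $x \in X_n$, or $\infty$ if there is none. Then $u(y)$ is the least $n$ with $y \in SX_n$. Fix $m$ such that $am>m+1$.

\begin{lemma}\label{blocks}
For all $i \in \Z$, there are continuous functions $f^i_s \ge 0$ on $X$ such that $\sum_s f^i_s \ge a$ on $X_{i+m} \setminus X_i$, while $\sum_s f^i_s(s^{-1}y)$ is at most one for all $y \in X$, and is zero for all $y \in SX_{i-1}$.
\end{lemma}

\begin{proof}
Put $Z = Z_{i+m+1} \setminus Z_i$. Every measurable $Y \subseteq Z$ satisfies $\Phi(Z_i \cup Y) \ge \Phi(Z_i)$, by minimality if $i \ge 0$, and by expansion otherwise. That is,
\[
\mu(SY \setminus SZ_i) \ge a\mu(Y).
\]
Call a family $(\phi_s)_{s \in S}$ of non-negative measurable functions vanishing off $Z$ \emph{feasible} if $\sum_s \phi_s(s^{-1}y) \le 1_{X \setminus SZ_i}(y)$ almost everywhere. The corresponding sums $\sum_s \phi_s$ form a weakly compact convex subset of $L^2(Z)$. If none of them is at least $a$ almost everywhere on $Z$, then the Hahn--Banach theorem gives a non-negative $\psi \in L^2(Z)$ such that $\int \psi\sum_s \phi_s<a\int \psi$ for all feasible families. Extend $\psi$ by zero, and consider the feasible family in which each $y \in SZ \setminus SZ_i$ gives its entire unit to a neighbor in $Z$ at which $\psi$ is largest. For this family,
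\[
\int \psi\sum_s \phi_s = \int_0^\infty \mu(S\{\psi>r\} \setminus SZ_i)\,dr \ge a\int \psi,
\]
a contradiction.

So fix a feasible family whose sum is at least $a$ almost everywhere on $Z$, and let $f^i_s(x)$ be the average of $\phi_s$ over $B(x,\delta)$. This is a convolution, so it is continuous. As $sB(x,\delta) = B(sx,\delta)$, conditions (a) and (b) give the desired inequalities when $\delta$ is sufficiently small.
\end{proof}

Set $f_s = \sum_{i \in \Z}1_{X_{i+m} \setminus X_i}f^i_s$. If $t(x)<\infty$, then $x$ lies in exactly $m$ of the sets $X_{i+m} \setminus X_i$, so $\sum_s f_s(x) \ge am$. If the $i$th term of $f_s(x)$ is non-zero, then $i \le u(sx) \le t(x) \le i+m$. It follows that $\sum_s f_s(s^{-1}y) \le m+1$ for all $y$, and that the functions $f_s$ satisfy condition (5).

Fix $\xi$ with $(m+1)\xi<1<am\xi$, and a power of two $k$ with $k(am\xi-1)>2|S|$. On each set $t^{-1}(n)$, the function $f_s$ agrees with a continuous function on $X$. Using a fine grid, depending on $n$, we can therefore find a polyhedral $\N$-valued function $g_s$ on $t^{-1}(n)$ with $k\xi f_s-2 \le g_s \le k\xi f_s$. Setting $g_s=0$ on $t^{-1}(\infty)$ completes the construction.
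\end{proof}

\begin{proposition}\label{null}
Suppose that $N \subseteq X$ is a null $G_S$-invariant Borel set. Then the restriction of $G_S$ to $N$ has a Borel perfect matching.
\end{proposition}

\begin{proof}
Take $m$, $k$, $t$, $u$, and $g_s$ from Proposition \ref{height}. Identify the vertices $x^\pm$ of the double of $G_S$ with $(x,\pm1) \in \R^{D+1}$. The group $X \times \{\pm1\}$ acts freely on this compact set by linear isometries, so the results of \S\ref{polyhedral} apply.

Define the \emph{height} of $x^+$ to be $t(x)$, and that of $y^-$ to be $u(y)$. Let $V$ be the set of points of finite height, and let $H$ be the graph on $V$ joining $x^+$ to $(sx)^-$ whenever $g_s(x)>0$. The points of each finite height form a polyhedral set, and edges of $H$ change the height by at most $m$. Let $\calA$ be the algebra of subsets of $V$ whose points of each height form a polyhedral set. The balls of a given radius around the points of a given height involve only finitely many heights, so $\calA$ is local.

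To see that $\calA$ has short trails, take an $\calA$-measurable network over $H$. Let $\lambda$ be the constant of Proposition \ref{poly:short} for its degree, and let $b \ge 1$ bound the difference in height across its wires. Divide the heights into consecutive intervals of $b\lambda^2$ integers, and the switches into the corresponding layers. A trail of length $\lambda^2$ meets at most two layers, so Proposition \ref{poly:layers} gives an $\calA$-measurable $\lambda^2$-short setting.

The functions $g_s$ define an $\calA$-measurable $k$-solution of the matching constraints on $H$, whose excess is everywhere positive. Proposition \ref{halving} therefore gives an $\calA$-measurable flexible $1$-solution $g$.

It remains to eliminate lines. The wires of the line network of $g$ can join switches of very different heights, but its restriction to the switches below any given height is polyhedral. Now let $\lambda$ be the constant of Proposition \ref{poly:short} for the degree of this network, put $n = \lambda^4$, and let $b$ bound the difference in height between two points of a cell. Divide the switches into layers using intervals of $2nm+m+2b+1$ heights. By Proposition \ref{poly:layers}, there is a Borel setting $\sigma$ in which no trail of length $n$ meets at most four layers.

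Suppose that $(x_j)_{j \in \Z}$ is a line of $g_\sigma$, and set $t_j = t(x_j)$. As $x_{j+1}$ is a child of $x_j$ and a neighbor of $x_{j+2}$, we have
\[
t_{j+2} \ge u(x_{j+1}) \ge t_j-m.
\]
The sums $z_j = t_j+t_{j+1}$ are natural numbers, so $z_0,z_{-n},z_{-2n},\ldots$ is not strictly decreasing. Fix $i$ with $z_{i+n} \le z_i$. For $i \le j<i+n$, the differences $z_{j+1}-z_j = t_{j+2}-t_j$ are at least $-m$, and their sum is not positive, so their absolute values sum to at most $2nm$. Hence the numbers $t_j$, for $j$ in this range and of a given parity, lie in an interval of length $2nm$. The heights of $x_j^+$ and $x_{j+1}^-$ lie between $t_j-m$ and $t_j$. So the heights of the roots of their cells lie in two intervals of length $2nm+m+2b$, and these roots lie in at most four layers. This contradicts Proposition \ref{Borel:lines}.

Thus $g_\sigma$ has no lines. As $t$ is finite on $N$, every point of $N$ has a child, so Proposition \ref{Borel:children} applies to the restriction of $G_S$ to $N$.
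\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:Lie}]
The Lyons--Nazarov theorem \cite[Remark 2.6]{LN} states that if $G$ is a bipartite locally finite Borel graph preserving a probability measure $\mu$, and there exists $c>1$ such that $\mu(N_G(Y)) \ge c\mu(Y)$ for every Borel set $Y$ spanning no edges, then $G$ has a Borel perfect matching on a conull invariant Borel set. A set spanning no edges of $G_S$ is disjoint from its translates by elements of $S$, so it has measure at most $1/2$. The theorem therefore applies to $G_S$, and Proposition \ref{null} supplies a Borel perfect matching on the remaining set.
\end{proof}

\begin{remark}
The results of \cite{BG,BdS} bound the norm of the operator $P$ of averaging over $S$, on the functions of mean zero, by some $\rho<1$. This implies that $S$ is expanding, since if $\mu(Y) \le 1/2$, then
\[
\mu(Y)^2 \le \mu(SY)\,\|P1_Y\|_2^2 \le \mu(SY)\,\mu(Y)\,\frac{1+\rho^2}{2}.
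\]
\end{remark}

\begin{remark}
In the proofs of Theorem \ref{intro:perfect} and Proposition \ref{null}, bipartiteness serves only to exclude odd cycles of the parent relation. We do not know whether Theorem \ref{intro:Lie} holds for infinite groups $X$ without this hypothesis.
\end{remark}

\end{document}
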